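\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\SU}{\mathit{SU}}
\newcommand{\SO}{\mathit{SO}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Hol}{\mathrm{Hol}}

\title{Bridgeless graphs, unit vector flows and {\itshape SU}(2)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every finite graph without bridges carries a flow whose values
are unit vectors in $\R^{3}$. This proves Jain's $S^{2}$-flow conjecture. The
conclusion persists when the flow equation is twisted by an arbitrary
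$\SO(3)$ connection on the graph.
\end{abstract}

\section{Introduction}

We prove the following statement, which was conjectured by Jain \cite{Jain}.
Our graphs are finite and may have loops and multiple edges. A \emph{bridge}
is an edge that lies on no cycle.

\begin{thm}\label{thm:main}
Let $\Gamma$ be a graph without bridges, with its edges oriented in any way.
Then one can assign a unit vector in $\R^{3}$ to each edge so that, at every
vertex, the vectors on the incoming edges have the same sum as the vectors on
the outgoing edges.
\end{thm}

Such an assignment is called an \emph{$S^{2}$-flow}. Its existence was known
for graphs with a nowhere-zero $4$-flow: these have three even subgraphs
covering each edge exactly twice, and each subgraph supplies one coordinate.
In the same way, the theorem of Bermond, Jackson and Jaeger \cite{BJJ} on
covers by seven even subgraphs gives every bridgeless graph a flow of unit
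vectors in $\R^{7}$; see \cite{MMRT}. Relations with integer flows were
developed by Thomassen \cite{Thomassen} and by Wang, Cheng, Luo and Zhang
\cite{WCLZ}, and constructions of $S^{2}$-flows on further families of cubic
graphs appear in \cite{HMM}. To our knowledge the general case has remained
open. (Jain proposed a second conjecture, on labelings of the sphere, which
together with the first would imply Tutte's $5$-flow conjecture.
Counterexamples to the second have been announced \cite{Ulyanov}, and we make
no claim about $5$-flows.)

Every flow vanishes on a bridge. Moreover, a cubic graph has a flow of unit
vectors in the plane only if it is bipartite \cite{Thomassen}. So the theorem
determines the dimension exactly:

\begin{cor}
The least $d$ such that every bridgeless graph has a flow of unit vectors in
$\R^{d}$ is $3$. \qed
\end{cor}

We shall in fact allow the vectors to have different lengths, and to be
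rotated as they travel along the edges. Write $V$ and $E$ for the sets of
vertices and edges, and $e^{-}$, $e^{+}$ for the initial and final vertices of
an edge $e$. Call a collection of positive weights $(\ell_{e})_{e\in E}$
\emph{admissible} if each edge $e$ lies on a cycle all of whose edges have
weight at least $\ell_{e}$.

\begin{thm}\label{thm:general}
Let $\Gamma$ be an oriented graph with admissible weights $\ell_{e}$, and let
a rotation $R_{e}\in\SO(3)$ be given for each edge. Then there are unit
vectors $p_{e}\in\R^{3}$ such that
\begin{equation}\label{eq:flow}
   \sum_{e^{-}=v}\ell_{e}\,p_{e} \;=\; \sum_{e^{+}=v}\ell_{e}\,R_{e}p_{e}
   \qquad\text{for all $v\in V$.}
\end{equation}
\end{thm}

Theorem~\ref{thm:main} is the case in which all $\ell_{e}=1$ and all
$R_{e}=1$.

The plan of the proof comes from Kronheimer and Mrowka's work on Dehn surgery
\cite{KM}. They assume that certain $\SU(2)$ representations do not exist, and
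use this to choose a holonomy perturbation in the sense of Floer
\cite{Floer,BD}. A stretching argument then kills an invariant which is
insensitive to the perturbation and is known to be non-zero. We take the same
steps on a graph. Here the invariant is a mapping degree, so no instantons are
needed, and the proof uses only calculus and singular cohomology.

Several other ingredients have precedents in the study of loop spaces. The
two-sphere of half great circles that we place on each edge is Bott's
generating variety for the loops on $\SU(2)$ \cite{Bott}. The comparison of
length with homological degree goes back to Gromov \cite{Gromov}, and its use
on high powers of a class appears in \cite{GH,HR}. Forcing a member of a
family through prescribed points by means of a cup power is a device of
Lusternik--Schnirelmann theory; see \cite{Guth}.

\section{Holonomy perturbations on a graph}

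Fix $\Gamma$, $\ell_{e}$ and $R_{e}$ as in Theorem~\ref{thm:general}. We may
assume that $E$ is non-empty, and we put
\[
      \Lambda=\sum_{e\in E}\ell_{e}.
\]
We regard $\Gamma$ as a $1$-dimensional cell complex, with each edge $e$
parametrized by $t\in[0,1]$ so as to run from $e^{-}$ to $e^{+}$.

Identify $\SU(2)$ with the unit quaternions, and $\R^{3}$ with the imaginary
quaternions. The round metric on $\SU(2)$ is invariant under left and right
multiplication and under inversion, and the distance from $g$ to $-g$ is
$\pi$. If $a$ and $b$ are smooth paths in $\SU(2)$, then their pointwise
product has derivative $a(a^{-1}a'+b'b^{-1})b$. Hence
\begin{equation}\label{eq:speed}
      |(ab)'| = |a^{-1}a'+b'b^{-1}|,
\end{equation}
and the lengths of the paths satisfy
\begin{equation}\label{eq:subadd}
      \len(ab)\le\len(a)+\len(b).
\end{equation}
For each edge, choose $r_{e}\in\SU(2)$ such that $R_{e}$ is conjugation by
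$r_{e}$.

\begin{defn}
A \emph{net} $\gamma$ of \emph{sign} $\sigma\in\{\pm1\}$ consists of an
element $k_{v}\in\SU(2)$ for each vertex and a smooth path
$\gamma_{e}:[0,1]\to\SU(2)$ for each edge, subject to
\[
      \gamma_{e}(0)=k_{e^{-}},\qquad
      r_{e}\,\gamma_{e}(1)\,r_{e}^{-1}=\sigma\,k_{e^{+}}.
\]
Its \emph{length} is $L(\gamma)=\sum_{e}\ell_{e}\len(\gamma_{e})$. Its
\emph{holonomy} along $e$ is
$\Hol_{e}(\gamma)=\gamma_{e}(0)^{-1}\gamma_{e}(1)$, which is the holonomy of
the connection $\gamma_{e}^{-1}d\gamma_{e}$. \qed
\end{defn}

Since $-1$ is central and conjugation by $r_{e}$ is a homomorphism,
\eqref{eq:subadd} gives:

\begin{lem}\label{lem:product}
If $\gamma$ and $\tilde\gamma$ are nets of signs $\sigma$ and $\tilde\sigma$,
then their pointwise product is a net of sign $\sigma\tilde\sigma$, and
$L(\gamma\tilde\gamma)\le L(\gamma)+L(\tilde\gamma)$. \qed
\end{lem}

A net of sign $+1$ can be turned into an ordinary map at a bounded cost in
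length. For each $e$, fix a geodesic $u_{e}:[0,1]\to\SU(2)$ from $1$ to
$r_{e}$, of length at most $\pi$. For a map $f:\Gamma\to\SU(2)$ that is
Lipschitz on each edge, write $L(f)=\sum_{e}\ell_{e}\len(f|_{e})$.

\begin{lem}\label{lem:hat}
Let $\gamma$ be a net of sign $+1$. There is a continuous map
$\hat\gamma:\Gamma\to\SU(2)$ equal to $k_{v}$ at each vertex $v$ and to
$u_{e}\gamma_{e}u_{e}^{-1}$ on each edge $e$. It satisfies
\[
      L(\hat\gamma)\le L(\gamma)+2\pi\Lambda.
\]
\end{lem}

\begin{proof}
The path $u_{e}\gamma_{e}u_{e}^{-1}$ runs from $k_{e^{-}}$ to $k_{e^{+}}$. By
\eqref{eq:subadd}, its length is at most $\len(\gamma_{e})+2\pi$.
\end{proof}

Let $P=(S^{2})^{E}$ be the space of all assignments of unit vectors to the
edges. Each $p\in P$ determines a net of sign $-1$, with $k_{v}=1$ for all $v$
and
\[
      \gamma_{e}(t)=\exp(\pi t\,p_{e}).
\]
This net has length $\pi\Lambda$, and its holonomy along every edge is $-1$.
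We shall perturb these holonomies in a way that depends on $p$. Put
\[
\begin{aligned}
      \xi_{v}(p)&=\sum_{e^{-}=v}\ell_{e}\,p_{e}
                   -\sum_{e^{+}=v}\ell_{e}\,R_{e}p_{e},\\
      \Phi(p)&=\frac12\sum_{v\in V}|\xi_{v}(p)|^{2}.
\end{aligned}
\]
The solutions of \eqref{eq:flow} are the zeros of $\Phi$ on $P$. Viewing
$\Phi$ as a quadratic function on $(\R^{3})^{E}$, we have
\[
      \nabla_{e}\Phi=\ell_{e}\,(\xi_{e^{-}}-R_{e}^{-1}\xi_{e^{+}}),
\]
where $\nabla_{e}$ is the gradient in the variable $p_{e}$.

\begin{defn}\label{def:pert}
For $\epsilon\in\R$ and $p\in P$, the \emph{perturbed net}
$\gamma^{\epsilon}(p)$ is given by
\[
      k_{v}=\exp(\epsilon\,\xi_{v}),\qquad
      \gamma_{e}(t)=\exp(\pi t\,p_{e})\,\exp\bigl(\epsilon\,\eta_{e}(t)\bigr),
\]
where $\xi_{v}=\xi_{v}(p)$ and
$\eta_{e}(t)=(1-t)\,\xi_{e^{-}}+t\,R_{e}^{-1}\xi_{e^{+}}$. \qed
\end{defn}

The path $\gamma_{e}$ starts at $\exp(\epsilon\xi_{e^{-}})$ and ends at
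$-\exp(\epsilon R_{e}^{-1}\xi_{e^{+}})$. So $\gamma^{\epsilon}(p)$ is a net of
sign $-1$, depending smoothly on $\epsilon$ and $p$. Its holonomy is
\[
      \Hol_{e}\bigl(\gamma^{\epsilon}(p)\bigr)
       =-\exp\bigl(-\epsilon\,\ell_{e}^{-1}\nabla_{e}\Phi\bigr)+O(\epsilon^{2}).
\]
This formula explains the name. In \cite{BD,KM}, a holonomy perturbation moves
one of the two holonomies of a boundary torus by minus the derivative of a
function of the other. Here the first role is played by the holonomy along an
edge, and the second by $p_{e}$, which one may think of as an infinitesimal
holonomy around the edge (see Section~\ref{sec:remarks}).

\section{Shortening the nets by perturbation}

If the flow equation has no solution, then a single perturbation shortens
every net in the family.

\begin{prop}\label{prop:shorten}
Suppose that no $p\in P$ satisfies \eqref{eq:flow}. Then there exist
$\epsilon>0$ and $\delta>0$ such that
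\[
      L\bigl(\gamma^{\epsilon}(p)\bigr)\le\pi\Lambda-\delta
      \qquad\text{for all $p\in P$.}
\]
\end{prop}

\begin{proof}
Apply \eqref{eq:speed} with $a(t)=\exp(\pi t p_{e})$ and
$b(t)=\exp(\epsilon\eta_{e}(t))$. We have $a^{-1}a'=\pi p_{e}$ and
$b'b^{-1}=\epsilon\eta_{e}'+O(\epsilon^{2})$, where
\[
      \eta_{e}'=R_{e}^{-1}\xi_{e^{+}}-\xi_{e^{-}}.
\]
Because $p_{e}$ is a unit vector, it follows that
\[
      |\gamma_{e}'(t)|=\pi+\epsilon\,\langle p_{e},\eta_{e}'\rangle
                        +O(\epsilon^{2}).
\]
The error terms are uniform on the compact set $P\times[0,1]$. Integrate over
$t$, multiply by $\ell_{e}$ and sum over the edges. Collecting the terms
belonging to each vertex, we obtain
\[
\begin{aligned}
   L\bigl(\gamma^{\epsilon}(p)\bigr)
     &=\pi\Lambda+\epsilon\sum_{e}\ell_{e}
        \bigl(\langle R_{e}p_{e},\xi_{e^{+}}\rangle
              -\langle p_{e},\xi_{e^{-}}\rangle\bigr)+O(\epsilon^{2})\\
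     &=\pi\Lambda-2\epsilon\,\Phi(p)+O(\epsilon^{2}).
\end{aligned}
\]
By hypothesis $\Phi$ has no zero on $P$, so it has a positive minimum
$\Phi_{0}$. For small enough $\epsilon>0$, the assertion holds with
$\delta=\epsilon\Phi_{0}$.
\end{proof}

\section{Proof of the theorems}

\subsection{Stretching the family}

We now multiply together $N$ independent copies of the perturbed family. This
turns the saving $\delta$ into $N\delta$. We shall see that a certain homotopy
invariant of the product must vanish once the saving exceeds a constant
independent of $N$. Homology and cohomology have real coefficients throughout.

For each number $\lambda$ that occurs as a weight, let
$\Gamma_{\lambda}\subset\Gamma$ be the union of the closed edges of weight at
least $\lambda$. By admissibility, each edge $e$ of $\Gamma_{\lambda}$ lies on
a cycle in $\Gamma_{\lambda}$. So the coefficient $c\mapsto c(e)$ is a
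non-zero linear function on the space of real $1$-cycles
$H_{1}(\Gamma_{\lambda})$. Avoiding finitely many hyperplanes, we can choose
\[
      c_{\lambda}\in H_{1}(\Gamma_{\lambda})\subset H_{1}(\Gamma)
\]
so that, for every edge $e$ of $\Gamma$,
\begin{equation}\label{eq:support}
      c_{\lambda}(e)\ne0\quad\Longleftrightarrow\quad\ell_{e}\ge\lambda.
\end{equation}
(For Theorem~\ref{thm:main} there is only one weight, and $c_{1}$ is any
nowhere-zero real flow.)

Let $N\ge4$ be an even integer, and let $I=E\times\{1,\dots,N\}$, ordered in
any way. For $i=(e,n)\in I$, write $e_{i}=e$ and $\lambda_{i}=\ell_{e}$. Thus
\begin{equation}\label{eq:total}
      \sum_{i\in I}\lambda_{i}=N\Lambda.
\end{equation}
Put $m=|I|$ and
\[
      X=P^{N}=(S^{2})^{I},\qquad Z=\prod_{i\in I}\Gamma_{\lambda_{i}}.
\]
The manifold $X$ has a fundamental class $[X]$ of degree $2m$. Let
$\zeta\in H_{m}(Z)$ be the cross product of the classes $c_{\lambda_{i}}$. Let
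$\nu\in H^{3}(\SU(2))$ be the orientation class, so that its $m$-fold cross
product $\nu^{\times m}$ generates the top cohomology of $\SU(2)^{I}$.

\begin{defn}
For a continuous map $F:X\times\Gamma\to\SU(2)$, define
\[
      \ev_{F}:X\times Z\to\SU(2)^{I},\qquad
      \ev_{F}(x,z)=\bigl(F(x,z_{i})\bigr)_{i\in I}.
\]
The \emph{degree} of the family $F$ is the real number
\[
      D(F)=\bigl\langle\,\ev_{F}^{*}(\nu^{\times m}),\;[X]\times\zeta\,\bigr\rangle.
\]
It depends only on the homotopy class of $F$. \qed
\end{defn}

We write $F_{x}$ for the map $F(x,\cdot):\Gamma\to\SU(2)$.

\begin{prop}\label{prop:long}
Let $F:X\times\Gamma\to\SU(2)$ be continuous, and suppose there is a constant
$K>0$ such that every $F_{x}$ is $K$-Lipschitz on every edge. If $D(F)\ne0$,
then
\[
      \sup_{x\in X}L(F_{x})\ge\pi(N-3)\Lambda.
\]
\end{prop}

\begin{proof}
We shall find a member of the family, and $m$ points of the graph, such that
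successive points on an edge are sent to nearly antipodal points of $\SU(2)$,
apart from a few exceptions near the vertices.

Fix $\theta$ with $0<\theta<\pi/2$. Let $T=\{e^{\bi s}\mid s\in\R\}$ be the
standard circle subgroup. The projection $\SU(2)\to\SU(2)/T=S^{2}$ is open, so
we can choose elements $a_{i}$, for $i\in I$, which lie within distance
$\theta$ of $1$ and whose cosets $a_{i}T$ are pairwise disjoint. Choose $\tau$
with $0<\tau<1/2$, small enough that
\begin{equation}\label{eq:tau}
      K\tau<\dist(a_{i}T,a_{j}T)\qquad\text{whenever $i\ne j$.}
\end{equation}

Let $\psi:[0,1]\to[0,1]$ be a continuous function that vanishes at $0$ and $1$
and equals $1$ on $[\tau,1-\tau]$. Let $\chi:\R\to[0,1]$ be a continuous
function that vanishes on $(-\infty,0]$ and equals $1$ on $[\tau,\infty)$.
Define $\kappa:\Gamma\times\Gamma\to[0,1]$ by
\[
      \kappa(y,y')=\psi(t)\,\psi(t')\,\chi(t-t')
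\]
if $y$ and $y'$ are interior points of the same edge, with parameters $t$ and
$t'$, and by $\kappa(y,y')=0$ otherwise. This function is continuous, because
the displayed expression vanishes on the boundary of the unit square. For
$z\in Z$ put
\[
      \rho_{i}(z)=\sum_{j\in I}\kappa(z_{i},z_{j}).
\]
This is a continuous substitute for the number of points that precede $z_{i}$
on its edge.

Consider the map $\Psi:X\times Z\to\SU(2)^{I}$ with components
\[
      \Psi_{i}(x,z)=F(x,z_{i})\,\exp\bigl(-\pi\bi\,\rho_{i}(z)\bigr).
\]
Scaling the functions $\rho_{i}$ to zero gives a homotopy from $\Psi$ to
$\ev_{F}$. Since $D(F)\ne0$, we have $\Psi^{*}(\nu^{\times m})\ne0$. The class
$\nu^{\times m}$ restricts to zero on the complement of any point of
$\SU(2)^{I}$, so $\Psi$ is surjective. In particular there is a pair $(x,z)$
with
\begin{equation}\label{eq:hit}
      F_{x}(z_{i})=a_{i}\exp\bigl(\pi\bi\,\rho_{i}(z)\bigr)
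      \qquad\text{for all $i\in I$.}
\end{equation}

For each $i$, choose an edge of $\Gamma_{\lambda_{i}}$ containing $z_{i}$, and
a parameter $t_{i}\in[0,1]$ that represents $z_{i}$ on this edge. (There is a
choice only when $z_{i}$ is a vertex.) Let $I_{e}\subset I$ be the set of
indices for which the chosen edge is $e$. These sets partition $I$. If
$i\in I_{e}$ then $\ell_{e}\ge\lambda_{i}$, so \eqref{eq:total} gives
\begin{equation}\label{eq:count}
      \sum_{e}\ell_{e}\,|I_{e}|\ge N\Lambda.
\end{equation}

Fix an edge $e$. By \eqref{eq:hit}, the point $F_{x}(z_{i})$ lies on $a_{i}T$.
So \eqref{eq:tau} and the Lipschitz bound imply that
\[
      |t_{i}-t_{j}|>\tau\qquad\text{for distinct $i,j\in I_{e}$.}
\]
Each of the intervals $[0,\tau)$ and $(1-\tau,1]$ therefore contains at most
one of these parameters, and at least $|I_{e}|-2$ of them lie in
$[\tau,1-\tau]$. For $i\in I_{e}$ with $t_{i}$ in this middle interval, the
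same separation shows that
\[
      \rho_{i}(z)=\sum_{j\in I_{e},\;t_{j}<t_{i}}\psi(t_{j}).
\]
Thus if $t_{i}<t_{j}$ are consecutive parameters in the middle interval, then
$\rho_{j}(z)=\rho_{i}(z)+1$. With $g=\exp(\pi\bi\rho_{i}(z))$, equation
\eqref{eq:hit} now reads
\[
      F_{x}(z_{i})=a_{i}\,g,\qquad F_{x}(z_{j})=-a_{j}\,g.
\]
These two points are at distance at least $\pi-2\theta$. There are at least
$|I_{e}|-3$ such consecutive pairs, and they bound non-overlapping
subintervals of $e$. Hence
\[
      \len(F_{x}|_{e})\ge(\pi-2\theta)\,(|I_{e}|-3).
\]
Multiplying by $\ell_{e}$, summing, and using \eqref{eq:count}, we find that
\[
      L(F_{x})\ge(\pi-2\theta)(N-3)\Lambda.
\]
As $\theta$ can be arbitrarily small, the proposition follows.
\end{proof}

For $x=(p^{1},\dots,p^{N})\in P^{N}$, form the net
\[
      \gamma=\gamma^{\epsilon}(p^{1})\,\gamma^{\epsilon}(p^{2})\cdots
             \gamma^{\epsilon}(p^{N}).
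\]
Its sign is $+1$ because $N$ is even, so Lemma~\ref{lem:hat} provides a map
$\hat\gamma$. Letting $x$ vary, we obtain a family
\[
      F^{N,\epsilon}:X\times\Gamma\to\SU(2),\qquad
      F^{N,\epsilon}_{x}=\hat\gamma.
\]
On each edge it is a smooth function of $(\epsilon,x,t)$. In particular, for
fixed $N$ and $\epsilon$, it satisfies the Lipschitz hypothesis of
Proposition~\ref{prop:long}.

\begin{cor}\label{cor:vanish}
If no $p\in P$ satisfies \eqref{eq:flow}, then $D(F^{N,0})=0$ for all
sufficiently large even $N$.
\end{cor}

\begin{proof}
Take $\epsilon$ and $\delta$ from Proposition~\ref{prop:shorten}; they do not
depend on $N$. Lemmas~\ref{lem:product} and~\ref{lem:hat} give
\[
      L(F^{N,\epsilon}_{x})\le N(\pi\Lambda-\delta)+2\pi\Lambda
      \qquad\text{for all $x\in X$.}
\]
When $N\delta>5\pi\Lambda$, the right-hand side is less than
$\pi(N-3)\Lambda$. For such $N$, Proposition~\ref{prop:long} shows that
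$D(F^{N,\epsilon})=0$. Decreasing $\epsilon$ to zero is a homotopy from
$F^{N,\epsilon}$ to $F^{N,0}$.
\end{proof}

\subsection{Completing the proof}

It remains to compute the degree of the unperturbed family.

\begin{prop}\label{prop:nonzero}
For every even $N\ge4$, the degree $D(F^{N,0})$ is non-zero.
\end{prop}

\begin{proof}
Let $G:X\times\Gamma\to\SU(2)$ be equal to $1$ at the vertices, and be given
on the edge $e$ by
\[
      G(x,t)=\exp(\pi t\,p^{1}_{e})\cdots\exp(\pi t\,p^{N}_{e}).
\]
This expression equals $1$ at $t=0$ and $t=1$. The family $F^{N,0}$ is
obtained by conjugating it by $u_{e}(t)$. Conjugating instead by $u_{e}(st)$,
for $0\le s\le1$, keeps the values at the vertices equal to $1$ and gives a
homotopy from $G$ to $F^{N,0}$. So it is enough to compute $D(G)$.

Let $\omega_{j}\in H^{2}(X)$ be the pull-back of the orientation class of the
sphere indexed by $j\in I$. As $H^{3}(X)=0$, the K\"unneth theorem lets us
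write
\[
      G^{*}\nu=\sum_{j\in I}\omega_{j}\times b_{j},
      \qquad b_{j}\in H^{1}(\Gamma).
\]
We claim that, with a suitable orientation of $\SU(2)$,
\begin{equation}\label{eq:bj}
      \langle b_{j},c\rangle=c(e_{j})
      \qquad\text{for all $c\in H_{1}(\Gamma)$.}
\end{equation}

To see this, let $j=(e,n)$. Restrict $G$ to $S^{2}\times\Gamma$ by letting
$q=p^{n}_{e}$ vary and setting all the other coordinates of $X$ equal to
$\bi$. The restriction sends $S^{2}\times V$ to $1$. So
$\langle b_{j},c\rangle$ is the sum, over all edges $e'$, of $c(e')$ times the
degree of the resulting map
\[
      \bigl(S^{2}\times[0,1],\;S^{2}\times\{0,1\}\bigr)\to(\SU(2),1)
\]
on the edge $e'$. For $e'\ne e$ this map has image in $T$, and its degree is
zero. For $e'=e$ it is the composite of $(q,t)\mapsto\exp(\pi tq)$ with the
self-map
\[
      g\mapsto e^{(n-1)\bi\,\dist(1,g)}\;g\;e^{(N-n)\bi\,\dist(1,g)}
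\]
of $\SU(2)$. The first map identifies the suspension of $S^{2}$ with $\SU(2)$,
and we orient $\SU(2)$ by this identification. The second is homotopic to the
identity, as one sees by scaling the exponents. The composite therefore has
degree $1$, which proves \eqref{eq:bj}.

The class $\ev_{G}^{*}(\nu^{\times m})$ is the cup product, over $i\in I$, of
the classes
\[
      \sum_{j\in I}\omega_{j}\times\mathrm{pr}_{i}^{*}b_{j},
\]
where $\mathrm{pr}_{i}:Z\to\Gamma$ is the $i$-th coordinate. The $\omega_{j}$
have even degree and square zero, and their product evaluates to $1$ on $[X]$.
Expanding and using \eqref{eq:bj}, we obtain
\[
      D(G)=\pm\sum_{w}\;\prod_{i\in I}c_{\lambda_{i}}(e_{w(i)}),
\]
where $w$ runs through the permutations of $I$ and there is a single overall
sign.

By \eqref{eq:support}, the term belonging to $w$ vanishes unless
$\lambda_{w(i)}\ge\lambda_{i}$ for all $i$. Summing these inequalities over
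$i$ shows that they must all be equalities. For a permutation that preserves
the weights in this way, the term is
\[
      \prod_{j\in I}c_{\lambda_{j}}(e_{j})
        =\prod_{e\in E}c_{\ell_{e}}(e)^{N}.
\]
This number is non-zero and independent of $w$. The identity is one such
permutation, so $D(G)\ne0$.
\end{proof}

If \eqref{eq:flow} had no solution in unit vectors, then
Corollary~\ref{cor:vanish} and Proposition~\ref{prop:nonzero} would contradict
each other for large even $N$. This proves Theorem~\ref{thm:general}, and with
it Theorem~\ref{thm:main}. \qed

\subsection{Additional remarks}\label{sec:remarks}

The freedom to vary the weights gives extra information even about flows of
unit vectors. At a vertex of degree three, the vectors of an $S^{2}$-flow
automatically lie in a plane. The same can be arranged at vertices of any
degree.

\begin{cor}
Every bridgeless graph has an $S^{2}$-flow in which, for each vertex $v$, the
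vectors on the edges at $v$ lie in a common $2$-dimensional subspace.
\end{cor}

\begin{proof}
Discard isolated vertices. Replace each vertex $v$, of degree $d$, by a
directed cycle $C_{v}$ of length $d$, attaching one old edge-end to each
vertex of $C_{v}$. Give the old edges weight $1$ and the new edges weight
$M>1$. These weights are admissible, since every cycle of the old graph can be
completed by arcs of the cycles $C_{v}$. Apply Theorem~\ref{thm:general} with
all $R_{e}=1$.

Where an old edge $e$ meets $C_{v}$, the flow equation says that
$\pm p_{e}=M(q'-q)$, where $q$ and $q'$ are the unit vectors on the two
adjacent edges of $C_{v}$. Summing around $C_{v}$ shows that the $p_{e}$ form
an $S^{2}$-flow on the old graph. We also see that $|q'-q|=1/M$ and that
$p_{e}$ is orthogonal to $q+q'$. Let $M$ tend to infinity along a sequence for
which all the unit vectors converge. The vectors on $C_{v}$ then have a common
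limit, and it is orthogonal to the limit of $p_{e}$ for every edge $e$ at $v$.
\end{proof}

For planar graphs, duality turns Theorem~\ref{thm:general} into a statement
about distances.

\begin{cor}
Let $H$ be a planar graph with positive lengths assigned to its edges, and
suppose that on every cycle the greatest length occurs at least twice. Then
the vertices of $H$ can be mapped to $\R^{3}$ so that the two ends of each
edge are at the assigned distance.
\end{cor}

\begin{proof}
We may take $H$ to be connected. Let $\Gamma$ be a planar dual of $H$, with
the given lengths as weights. If admissibility failed at an edge $e$, then
$\Gamma$ would have a minimal edge cut containing $e$ in which all the other
edges had smaller weight. This is excluded, because the minimal cuts of
$\Gamma$ are the cycles of $H$. So $\Gamma$ has an $\R^{3}$-valued flow with
the prescribed lengths. By planar duality, this flow is the coboundary of an
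$\R^{3}$-valued function on the vertices of $H$.
\end{proof}

When all the lengths are equal, this corollary also follows from the four
color theorem, by sending the colors to the vertices of a regular tetrahedron.
The proof above does not use that theorem.

Finally, suppose that $\Gamma$ is embedded in $S^{3}$, and consider a path of
$\SU(2)$ representations of the fundamental group of its complement, starting
at the trivial representation. To first order, the relations at the vertices
say that the derivatives of the meridional holonomies form a flow. An
$S^{2}$-flow is thus an infinitesimal representation in which all the
meridians turn through the same angle. Kronheimer and Mrowka \cite{KM-Tait}
used instanton homology to prove that the complement of a bridgeless spatial
cubic graph has an $\SO(3)$ representation in which every meridian is a
rotation through $\pi$. Theorem~\ref{thm:main} is the counterpart of their
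result for infinitesimal angles. We do not know whether such representations
exist for all the angles in between.

\end{document}
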